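\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lla}{Assumption LLA($\nu,C$)}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sz}{S^{\mathrm z}}
\newcommand{\Sx}{S^{\mathrm x}}

\title{A Short Proof of Many-Body Localization\\ under Limited Level Attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Imbrie's theorem that a random Ising chain in a weak transverse field is many-body localized if its level attraction is limited. The Hamiltonian is diagonalized by a circuit with two layers of gates on each length scale. Products of small denominators are controlled by a covering argument and a one-variable estimate for the exact eigenvalues of boxes.
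\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Strong disorder localizes a single quantum particle. Whether it can localize an extensive interacting system at all energies is a question going back to Anderson \cite{A}. Perturbative arguments indicate that it can \cite{BAA,GMP}. The main danger is that rare resonant regions may act as baths for their surroundings \cite{DH}.

On a finite interval $\Lambda\subset\mathbb Z$, consider
\begin{equation}
H=H_\Lambda=\sum_{x\in\Lambda}h_x\Sz_x+\gamma\sum_{x\in\Lambda}\Gamma_x\Sx_x+\sum_{x:\,\{x,x+1\}\cap\Lambda\ne\emptyset}J_x\Sz_x\Sz_{x+1}.
\end{equation}
Here $\Sx_x,\Sz_x$ are Pauli matrices, and $\Sz_x=1$ for $x\notin\Lambda$. The \emph{couplings} $h_x,\Gamma_x,J_x$ are independent, take values in $[-1,1]$, and have densities bounded by $\rho_0$. We regard them as located at $x$.

The basic mathematical result on this model is due to Imbrie \cite{I}, who derived localization of all eigenstates from a hypothesis on level spacings. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} reworked the part of his argument that concerns intervals without resonances, and deduced the absence of normal heat conduction with no such hypothesis. Their construction is tested numerically in \cite{SS}. Other rigorous results concern the quantum sun model \cite{DHa} and the XXZ chain in fixed energy intervals \cite{EK}. The recent notes \cite{H} describe the treatment of a chain with many resonant regions as a substantial remaining challenge. I know of no proof of Imbrie's theorem other than the original one.

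\subsection{Results}

The hypothesis is that of \cite{I}. As in that paper, it is applied to boxes in arbitrary position.

\begin{lla}
For every finite interval $Q$ and every $\delta>0$, the eigenvalues of $H_Q$ satisfy
$P(\min_{\alpha\ne\beta}|E_\alpha-E_\beta|<\delta)\le\delta^\nu C^{|Q|}$.
\end{lla}

In particular the spectrum is almost surely simple. Write $\langle\,\cdot\,\rangle_\alpha$ for the expectation in an eigenstate of $H$, and $\langle\cO;\cO'\rangle_\alpha=\langle\cO\cO'\rangle_\alpha-\langle\cO\rangle_\alpha\langle\cO'\rangle_\alpha$.

\begin{theorem}\label{main}
Fix $\nu>0$, $C$ and $\rho_0$. There is $\kappa>0$ such that, for all sufficiently small $\gamma>0$, LLA($\nu,C$) implies the following bounds, uniformly in $\Lambda$. For every $x\in\Lambda$,
\begin{equation}\label{T1}
\mathbb E\,\min_\alpha|\langle\Sz_x\rangle_\alpha|\ge1-\gamma^\kappa .
\end{equation}
Let $r=y-x\ge1$, and let $\cO,\cO'$ have norm at most $1$ and be supported in $(-\infty,x]$ and $[y,\infty)$, respectively. Then
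\begin{align}
P\Big(\max_\alpha|\langle\cO;\cO'\rangle_\alpha|>\gamma^{r/2}\Big)&\le\gamma^{\kappa(1+\log^2r)},\label{T2}\\
\mathbb E\,\max_\alpha|\langle\cO;\cO'\rangle_\alpha|&\le\gamma^{\kappa(1+\log^2r)}.\label{T3}
\end{align}
\end{theorem}

This contains Theorem 1.1 of \cite{I}. The minimum and maximum control any normalized average over eigenstates. If $\cO_i,\cO_j$ are products of Pauli matrices within distance $w$ of $i\ne j$, and $|i-j|\ge6w$, then $r\ge\frac23|i-j|$. We thus recover the rate $\gamma^{|i-j|/3}$ and the probability bounds of that theorem. Some separation of the two neighborhoods is necessarily implicit in \cite{I}, since \eqref{T1} shows that $\langle\Sx_i;\Sx_i\rangle_\alpha$ is typically close to $1$. We do not prove LLA.

\subsection{Methods}

The outline is Imbrie's. Off-diagonal terms are rotated away on a geometric sequence of scales. Isolated resonant blocks are diagonalized exactly and contracted to points. Graphs whose order exceeds their length are resummed, and the rest are estimated probabilistically. The splitting of the generator in Section \ref{s:pert} is a version of the gap graphs of \cite{I} and the triads of \cite{DGHP}. The hierarchy of isolated blocks comes from \cite{FS}, and its probability recursion follows \cite{vDK}. Three changes account for the simplification.

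\begin{enumerate}
\item \emph{Each rotation consists of two layers of disjoint gates.} The number of graphs is then exponential in their order. One count serves for both operator bounds and probabilities, with no factorials, equivalence classes or laces. Local conjugations have been used for gapped chains in \cite{FP}, and circuits were proposed as a description of localized eigenstates in \cite{BN}.

\item \emph{Denominators are compared directly with exact spectra of boxes} (Lemma \ref{ladder}). We never differentiate an effective Hamiltonian, and we need no intermediate assumptions on level statistics. Near a resonance, all terms are set aside without being estimated.

\item \emph{A covering argument replaces the fractional moments, Jacobian and erasure procedure of \cite{I}.} If the product of the denominators of a graph is too small, then a subfamily with disjoint windows is already to blame (Lemma \ref{cover}). This is in the spirit of Siegel's count of small divisors \cite{S}. Each window is handled by a one-variable estimate of Wegner's type \cite{W} (Lemma \ref{wegner}). Inside a resonant block, this estimate uses Imbrie's observation that scaling the couplings scales the energy differences.
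\end{enumerate}

The only outside results needed are Rellich's theorem that the eigenvalues of a Hermitian pencil $A+pB$ can be labelled to be analytic in $p\in\mathbb R$, the first-order perturbation formula for a simple eigenvalue \cite{K}, and elementary measure theory.

\section{First Step}

This section is for orientation only. The first step is the case $k=0$ of Section \ref{s:gen}.

Let $D_0$ be the diagonal part of $H$. Flipping the spin at $x$ changes $D_0$ by
\[
\pm2(h_x+J_x\sigma_{x+1}+J_{x-1}\sigma_{x-1}).
\]
Take a threshold $e^{-\lambda}$ that is a small power of $\gamma$. Where this energy change is not much below the threshold, dividing $\gamma\Gamma_x\Sx_x$ by it gives a small generator. The associated rotation removes the spin flip and leaves commutators of order $\gamma^2$ and higher. Terms near the remaining sites are set aside. When a cluster of such sites is small and isolated on the current scale, everything set aside near it is diagonalized exactly.

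A worst-case induction along these lines fails. An interval of length $L$ supports exponentially many transitions, so we can only ask that their denominators exceed $e^{-\lambda L}$. Each scale would then reduce the decay rate by a fixed amount, and there are infinitely many scales. As explained in \cite{I,DGHP}, one has to show that the denominators entering a single matrix element are not all small at once. We therefore record them in a graph. We shall see that, with high probability, their product costs only $e^{O(\lambda)}$ per unit of order, regardless of how many scales contribute.

\section{The General Step}\label{s:gen}

\subsection{Conventions}

Put $L_k=(3/2)^k$ for $k\ge0$, so that $\sum_{i<k}L_i\le2L_k$ and $\sum_i1/L_i=3$. We make no attempt to optimize the constants
\begin{gather*}
R=10^3,\qquad R_1=100R,\qquad R_2=100R_1,\qquad \ell_k=10^4R_2(k+1)^2L_k,\\
\eta=10^{-5},\qquad b_1=100R_2,\qquad\Theta=10^5b_1,\qquad b=4\Theta^2,\qquad M=10^7b .
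\end{gather*}
Define $\lambda$ by $\gamma=e^{-M\lambda}$. The letter $K$ denotes numerical constants that may change from line to line. We take $\gamma$ small, and hence $\lambda$ large, in terms of all these constants and of $\nu,C,\rho_0$.

For an interval $I$, let $I^+$ be $I$ together with its two neighboring sites. An operator \emph{has interval $I$} if it is supported in $I^+$ and changes only spins in $I$. We then call $I^+$ its support. An \emph{entry} on $I$ is a pair of configurations on $I^+$ that agree off $I$. Its \emph{flips} are the sites where they differ. Spins outside $\Lambda$ are always $+$.

The sets $[nL_k,(n+1)L_k)\cap\mathbb Z$ are the \emph{tiles} of step $k$. Each step makes two kinds of decisions: it marks some tiles, and it declares some tiles to be centers. The list of all these decisions is the \emph{record}. With the record held fixed, every operator below is given by a formula in the couplings (put $1/0=0$). The \emph{range} of an operator is the smallest interval containing its support and the locations of the couplings in this formula.

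At step $k$, $\mathbb Z$ is partitioned into intervals called \emph{cells}. These are single sites when $k=0$, and later steps only merge them. Let $|X|_k$ be the number of cells meeting $X$, and put
\[
d_k(x,y)=|[x,y]|_k-1\quad(x\le y),\qquad n_k(I)=\max(|I|_k,L_k).
\]
Let $\cN_k(X)$ be the set of sites within $d_k$-distance $RL_k$ of $X$ and, if $k\ge1$, also within $d_{k-1}$-distance $3R_1L_k$ of $X$.

\subsection{Graphical Sums}

A \emph{graph} is a finite rooted tree. Each node has a step $i$, an interval, an entry on that interval, and an \emph{order}. The step of a child is at most that of its parent. The intervals of a node of step $i$ and of its children lie in a common interval of at most $30R_2L_i$ sites. There are three kinds of nodes.

\begin{itemize}
\item A \emph{leaf} of step $i$ with interval $I$ has order $n_i(I)$. The order of any other node is the sum of the orders of its children.

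\item A \emph{division node} $v$ of step $i$ has order between $L_i$ and $5L_i$, and no other division node of step $i$ lies below it. We write $L_v=L_i$. It has a main child, with an off-diagonal entry on an interval $I$, and at most two children with diagonal entries. Its own interval $[p,q]$ contains $I$, and its entry extends that of the main child without adding flips. If $p<\min I$, then the interval of a diagonal child contains $[p,\min I-1]$, and the entry of that child agrees there with the entry of $v$. The same holds on the right, and each diagonal child serves at least one side in this way.

The node also carries a \emph{denominator} $\Delta_v=D_i(\tau)-D_i(\tau')$, where $D_i$ is the diagonal Hamiltonian of step $i$, constructed below. The configurations $\tau,\tau'$ are obtained from the entry of $v$ by setting spins to $+$ outside $[p-1,q+1]$, and possibly also at $p-1$ or $q+1$.

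\item A \emph{product node} of step $i$ has two children: a division node of step $i$, and its \emph{host}, which has order at least $L_i$. The children are \emph{linked}, meaning that a flip of one lies in the support of the other. The interval of the node is the union of their intervals. Its entry is the product, in either order, of their entries viewed as matrix units.
\end{itemize}

The order of a node of step $i$ with interval $I$ is at least $n_i(I)$. Let $N(g)$ be the order of the root of $g$. Define the \emph{cost} and the \emph{weight} of $g$ by
\begin{equation}
u(g)=\sum_vu_v,\qquad w(g)=\gamma^{N(g)}\prod_v100\,e^{3u_v},\qquad u_v=\big\lceil\log^+(1/|\Delta_v|)\big\rceil ,
\end{equation}
where $v$ runs over the division nodes.

\begin{lemma}\label{count}
There are at most $e^{KN}$ graphs with a given root interval and order at most $N$. The graphs with a given root interval, $N(g)\ge N_0\ge1$ and $u(g)\le(b+2)\lambda N(g)$ have total weight at most $\gamma^{(1-\eta/3)N_0}$.
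\end{lemma}

\begin{proof}
Division nodes of step $i$ have disjoint sets of leaves. So there are at most $N/L_i$ of them, and at most $3N$ division nodes in all. Each product node is the parent of a division node of the same step. Hence there are at most $KN$ nodes and $e^{KN}$ shapes.

At a non-leaf node of step $i$, we choose the steps and intervals of the children, together with a bounded amount of further data: the order of a product, or the end spins and the denominator of a division. This can be done in $(KL_i)^K$ ways, and $\sum_i(N/L_i)\log(KL_i)\le KN$. A leaf with interval $I$ has at most $4^{|I|+2}$ entries, and $|I|$ is at most $K$ times its order. These data determine the graph.

The second assertion follows by summing over the order, because $3(b+2)/M\le\eta/6$.
\end{proof}

\subsection{Starting Point for Step $k$}

At the start of step $k$ we have a set $\cS_k$ of sites, a unitary $U_k$, and a decomposition
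\begin{equation}
H_k=U_k^*HU_k=D_k+\sum_IV_I+F_k .
\end{equation}
Each $V_I$ is Hermitian and has interval $I$. The operator $F_k$ collects what has been set aside. The operator $D_k$ is a sum of diagonal terms of three kinds:
\begin{itemize}
\item the \emph{bare} terms of $D_0$;
\item \emph{perturbative} terms, which are the diagonal parts of certain $V_I$ from steps $i<k$, with $|I|_i<2L_i$;
\item \emph{block} terms. Each is supported in an interval $B$, called a block, that contains its range and lies inside one cell.
\end{itemize}
The inductive hypotheses are as follows.

\begin{enumerate}
\item[(H1)] Every interval $X$ satisfies $|X|-|X|_k\le18R_2L_k+|X|/100$. In particular $|X|\le2|X|_k+20R_2L_k$.

\item[(H2)] Each $V_I$ has $|I|_k\le500L_k$ and range within $d_k$-distance $10L_k$ of $I$. If the range of a $V_I$ or of a term of $D_k$ meets an interval $X$, then it lies in $\cN_k(X)$. Conjugation by $U_k$ or $U_k^*$ maps operators supported in $X$ to operators supported in $\cN_k(X)$. The operator $F_k$ is a sum of Hermitian operators, each with range within $d_k$-distance $\frac34R_1L_k$ of some site of $\cS_k$.

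\item[(H3)] If $V_I$ flips a spin in a block $B$, then $B\subset I$.

\item[(H4)] Each $V_I$ has a list of graphs with root interval $I$, determined by the record. Each matrix element of $V_I$ is bounded in modulus by the total weight of the listed graphs with that root entry. A listed graph satisfies $n_k(I)\le N(g)\le(1+\eta)n_k(I)$. Unless it is a single leaf, its root is a product node, all its division nodes have step less than $k$, and
\begin{equation}\label{straight}
N(g)\le(1+\eta)|I|_k .
\end{equation}
Every subtree has cost at most $(b+2)\lambda$ times its order, and $u_v\le2\lambda L_v$ for every division node.
\end{enumerate}

For $k=0$, take $U_0=1$, $F_0=0$, $\cS_0=\emptyset$ and $V_{\{x\}}=\gamma\Gamma_x\Sx_x$, with one leaf for each entry. By (H4) and Lemma \ref{count},
\begin{equation}\label{norm}
\|V_I\|\le\gamma^{0.9\,n_k(I)} .
\end{equation}

\subsection{The Resonant Set}

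An interval is \emph{resonant} in step $k$ in either of two cases:
\begin{enumerate}
\item[I.] It is an interval $Q\subset\Lambda$ with $|Q|\le30R_2L_k$, and $H_Q$ has two eigenvalues (counted with multiplicity) closer than $e^{-\lambda L_k}$.
\item[II.] It is the interval of a term $V_I$ whose list contains a graph with $u(g)>b\lambda N(g)$.
\end{enumerate}
Mark every tile that meets a resonant interval. Let $\cS_k'$ be the union of $\cS_k$ and the marked tiles. A site is \emph{regular} in step $k$ if its $d_k$-distance from $\cS_k'$ exceeds $R_1L_k$. Every $V_I$ whose interval contains a non-regular site will be moved into $F$.

The next lemma relates $D_k$ to the original Hamiltonian. For an operator $G$, write $G(\sigma)$ for the diagonal matrix element at the configuration $\sigma$.

\begin{lemma}\label{ladder}
Let $X$ be an interval with $|X|_k\le10RL_k$ that contains a regular site of $\Lambda$. Let $\sigma\ne\sigma'$ agree off $X$. Put $\Delta=D_k(\sigma)-D_k(\sigma')$ and $Q=\cN_k^3(X)\cap\Lambda$. Then $H_Q$ has simple spectrum, and it has eigenvalues $E_\alpha\neq E_\beta$ with
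\begin{equation}\label{gap}
|E_\alpha-E_\beta-\Delta|\le\gamma^{L_k/2},\qquad\text{so that}\qquad|\Delta|\ge\tfrac12e^{-\lambda L_k}.
\end{equation}
Moreover, if $G$ is supported in $Q$ and $\tilde G$ in $\cN_k(X)$, then the corresponding eigenstates of $H_Q$ satisfy
\begin{equation}\label{expect}
\big|\langle G\rangle_\alpha-\langle G\rangle_\beta-\tilde G(\sigma)+\tilde G(\sigma')\big|\le2\|U_k^*GU_k-\tilde G\|+\gamma^{L_k/2}\|G\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $T$ be the matrix unit $|\sigma\rangle\langle\sigma'|$ on the spins in $\cN_k(X)$. By (H2), $[D_k,T]=\Delta T$ and $[F_k,T]=0$. At most $KL_k^2$ of the $V_I$ fail to commute with $T$. Hence
\[
\|[H_k,T]-\Delta T\|\le\epsilon:=\gamma^{0.8L_k}.
\]
The partial isometry $\tilde T=U_kTU_k^*$ is supported in $\cN_k^2(X)$, so it commutes with $H-H_Q$. Viewed as an operator on the spins in $Q$, it satisfies $\|[H_Q,\tilde T]-\Delta\tilde T\|\le\epsilon$. The nonzero projection $\Pi=\tilde T^*\tilde T$ therefore satisfies $\|[H_Q,\Pi]\|\le2\epsilon$.

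Choose an eigenvector $\psi_\beta$ of $H_Q$ with $\|\Pi\psi_\beta\|\ge2^{-|Q|}$. Put $\phi'=\Pi\psi_\beta/\|\Pi\psi_\beta\|$ and $\phi=\tilde T\phi'$. These are orthogonal unit vectors, because $\tilde T^2=0$. They are approximate eigenvectors with eigenvalues $E_\beta$ and $E_\beta+\Delta$, and errors at most $3\cdot2^{|Q|}\epsilon$.

By (H1), $|Q|\le30R_2L_k$. Since $Q$ contains a regular site, its level spacing is at least $e^{-\lambda L_k}$. So, up to phases, $\phi'$ and $\phi$ lie within $\gamma^{0.7L_k}$ of $\psi_\beta$ and of a different eigenvector $\psi_\alpha$. This gives \eqref{gap}.

Finally, let $\xi$ be a unit vector for the spins outside $Q$. Then $U_k^*(\phi'\otimes\xi)=|\sigma'\rangle\otimes\chi$ and $U_k^*(\phi\otimes\xi)=|\sigma\rangle\otimes\chi$ for some $\chi$, where the first factor refers to $\cN_k(X)$. This gives \eqref{expect}.
\end{proof}

\subsection{Perturbation Step}\label{s:pert}

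Move the terms specified above into $F$. Call a remaining term $V_I$ \emph{short} if $|I|_k<2L_k$, and \emph{long} otherwise. For a short term, let $V_I^{\rm od}$ be its off-diagonal part, and put
\[
A_I(\sigma,\sigma')=\frac{V_I^{\rm od}(\sigma,\sigma')}{D_k(\sigma)-D_k(\sigma')},\qquad\text{so that}\qquad[A_I,D_k]=-V_I^{\rm od}.
\]

\paragraph{Splitting the generator.}
The denominator depends on spins outside $I^+$. For $p\le\min I$ and $q\ge\max I$, let $\Delta_{p,q}$ be its value when the spins outside $[p-1,q+1]$ are set to $+$. Define $\nabla_pf_{p,q}=f_{p,q}-f_{p+1,q}$ and $\nabla_qf_{p,q}=f_{p,q}-f_{p,q-1}$, except that $\nabla_p$ is the identity when $p=\min I$, and $\nabla_q$ is the identity when $q=\max I$. By telescoping, $A_I$ is the sum of the \emph{pieces}
\[
A_{I,[p,q]}(\sigma,\sigma')=V_I^{\rm od}(\sigma,\sigma')\,\nabla_p\nabla_q\frac1{\Delta_{p,q}} .
\]
Each piece is anti-Hermitian and has interval $[p,q]$.

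Suppose that both differences are present. Let $\delta$ be the minimum of $1$ and the moduli of the four denominators. Applying $1/a-1/a'=(a'-a)/(aa')$ repeatedly gives
\begin{equation}\label{diff}
\Big|\nabla_p\nabla_q\frac1\Delta\Big|\le\frac{|\nabla_p\nabla_q\Delta|}{\delta^2}+\frac{2\max|\nabla_p\Delta|\,\max|\nabla_q\Delta|}{\delta^3},
\end{equation}
where each maximum is over the two values of the other index. With only one difference, the bound is $|\nabla\Delta|/\delta^2$. With none, it is $1/\delta$.

For $p<\min I$, a term of $D_k$ contributes to $\nabla_p\Delta$ only if its support contains both $p-1$ and a flip. A bare term is too short for this, and a block term is excluded by (H3). So the term is perturbative, and its interval contains $[p,\min I-1]$. It is evaluated four times in $\nabla_p\Delta$ and eight times in $\nabla_p\nabla_q\Delta$, always at configurations that agree with $\sigma$ on $[p,q]\setminus I$. The same applies on the right.

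Now insert the graphical bounds for $V_I$ and for these perturbative terms. The matrix elements of a piece are then bounded by half the total weight of graphs whose root is a division node of step $k$. The order of such a node is at most $(1+\eta)(2+\frac83)L_k<5L_k$. By \eqref{gap}, it has $u_v\le2\lambda L_k$. Its children come from terms that were not resonant in their own steps, so each has cost at most $b\lambda$ times its order. The node therefore has cost at most $(b+2)\lambda$ times its order, and Lemma \ref{count} gives
\begin{equation}\label{Anorm}
\|A_{I,I'}\|\le\gamma^{0.9\,n_k(I')}.
\end{equation}

\paragraph{Two layers.}
Cut $\mathbb Z$ at the multiples of $100R_2L_k$. By (H1), each part meets many more than $100L_k$ cells. Subdivide it, by a fixed rule, into an even number of segments that each meet between $20L_k$ and $50L_k$ cells. Color the segments $1,2,1,2,\dots$

The \emph{gate} of a segment is the exponential of the sum of the $A_I$ with $\min I$ in that segment. It is supported within $5L_k$ cells of the segment, in an interval meeting at most $60L_k$ cells. Such intervals of the same color are disjoint and not adjacent. A gate contains at most $KL_k^4$ pieces, so by \eqref{Anorm} its pieces satisfy
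\begin{equation}\label{gate}
\sum\|A_{I,I'}\|\le\gamma^{0.8L_k},\qquad\sum\gamma^{-0.8|I'|_k}\|A_{I,I'}\|\le\gamma^{L_k/20}.
\end{equation}

Let $A^{(c)}$ and $V^{(c)}$ be the sums of the $A_I$ and of the $V_I^{\rm od}$ over the short terms of color $c$. Apply $e^{\ad A^{(2)}}e^{\ad A^{(1)}}$ to $H_k$. With $\varphi(z)=(e^z-1)/z$,
\[
e^{\ad A^{(2)}}e^{\ad A^{(1)}}D_k=D_k-\varphi(\ad A^{(2)})V^{(2)}-e^{\ad A^{(2)}}\varphi(\ad A^{(1)})V^{(1)} .
\]
The leading terms cancel the off-diagonal parts of the short terms. We add the diagonal parts of the short terms to $D$, as the perturbative terms of step $k$. Apart from the conjugated $F$, what remains is the long terms and nested commutators of one or more pieces with a $V_I$ or a $V_I^{\rm od}$. Each commutator has a coefficient of modulus at most $1$.

Give each commutator the union of the intervals of its constituents. Since there are only two layers, this union extends $I$ by at most $120L_k$ cells on each side. Expand all operators in matrix units. Two matrix units commute unless they are linked. So the commutators are bounded by graphs formed by successively attaching division nodes through product nodes. The spare factor $\frac12$ above accounts for the two choices $V_I$ and $V_I^{\rm od}$.

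Collect the long terms and the commutators by interval, and again call the results $V_I$. All their graphs now have order at least $2L_k$. All subtrees have cost at most $(b+2)\lambda$ times their order.

\subsection{Small Block Diagonalization}

A tile is a \emph{center} if it meets $\cS_k'$, and every site of $\cS_k'$ within distance $\ell_k$ of it lies in it or in the next tile to the right. Distinct centers are at least $\ell_k/2$ apart.

For each center, let $B_0\subset B\subset Y$ be the sets of sites within $d_k$-distance $1.05R_1L_k$, $1.1R_1L_k$ and $R_2L_k$ of it. By (H1), $|Y|\le26R_2L_k$, so the sets $Y$ are far apart.

At this stage, each summand of $F$ has its range within $d_k$-distance $(R_1+2R)L_k$ of a site of $\cS_k'$. Those near the center therefore have range in $B_0$, and the others are far from $Y$. Let $F_B$ be the sum of the former. Let $D_B$ be the sum of the terms of $D$ whose support meets $B_0$. These terms have range in $B$.

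For each configuration on $B\setminus B_0$, diagonalize $D_B+F_B$ by a fixed measurable rule. This gives a unitary $O_B$ that is supported in $B$ and commutes with all the other terms of $D$. Conjugate by $O_B$. Then $F_B$ is replaced by the block term
\[
O_B^*(D_B+F_B)O_B-D_B ,
\]
which we add to $D$. Each $V_I$ whose support meets $B$ is conjugated and given the interval $I\cup B\subset Y$. Finally, merge $Y$ into a single cell, and delete from $\cS_k'$ the sites in $Y$.

Doing this for all centers defines $\cS_{k+1}$, $H_{k+1}$ and
\[
U_{k+1}=U_ke^{-A^{(1)}}e^{-A^{(2)}}\prod_BO_B .
\]

\subsection{Proof of Inductive Bounds}

\emph{(H1).} A cell created in step $i$ merges at most $3R_2L_i$ cells, and at most $3+2|X|/\ell_i$ such cells meet $X$. Now sum over $i\le k$.

\emph{(H2).} The gates lengthen an interval by at most $240L_k$ cells, and $740L_k\le500L_{k+1}$. A piece $A_{I,I'}$ depends only on $V_I$ and on the terms of $D_k$ whose support meets $I$. So its range is within $d_k$-distance $13L_k\le10L_{k+1}$ of $I$. The gates of steps $0,\dots,k$ together enlarge a support by at most $240L_{k+1}$ cells on each side.

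A block unitary, a block term, and the terms conjugated by the block unitary all have range in one new cell. Their ranges have $d_k$-diameter at most $2.3R_1L_k$. These facts give the statements about $\cN_{k+1}$. The statement about $F$ holds because $(R_1+2R)L_k\le\frac34R_1L_{k+1}$.

\emph{(H3).} A commutator flips a spin only if one of its constituents does. A new block is a union of old cells, so it contains every old block that it meets. All terms whose support meets it have been enlarged to contain it.

\emph{(H4).} Discard the graphs of the terms conjugated by a block unitary. Discard also all graphs with $N(g)>(1+\eta)|I|_{k+1}$. Let $I$ be the new interval of the term in question, and let $n=n_{k+1}(I)$. In the first case $|I|_{k+1}=1$. In both cases
\[
N(g)\ge2L_k\ge(1+\eta)L_{k+1}.
\]
So every discarded graph has order at least $(1+\eta)n$.

At most $KL_k^2$ old intervals contribute to a given new one, and conjugation preserves the operator norm. By Lemma \ref{count}, the discarded contribution to any matrix element is at most
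\[
KL_k^2\,\gamma^{(1-\eta/3)(1+\eta)n}\le\gamma^n .
\]
We account for it by adding to the list one leaf of step $k+1$ for each entry. The new lists satisfy (H4).

\medskip
The construction is thus defined for every realization of the couplings. It remains to show that $\cS_k'$ is sparse.

\section{Probability of Resonances}

\subsection{Resonant Graphs}

Fix a graph $g$ from a list of step $k$, and let $N$ be its order. In this subsection the cells of step $k$ are called \emph{points}, and distance means $d_k$.

A division node $v$ is \emph{heavy} if $u_v\ge\Theta^2\lambda$. This implies $L_v\ge\Theta^2/2$. Put $j_v=u_v/(\Theta\lambda)$. The \emph{right window} of $v$ consists of the points within distance $j_v$ of its rightmost flip. The \emph{left window} is defined in the same way from the leftmost flip.

\begin{lemma}\label{cover}
If $u(g)>b\lambda N$, there is a family $\cV$ of heavy nodes with $\sum_{v\in\cV}u_v>b_1\lambda N$ whose right windows, or whose left windows, are pairwise disjoint.
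\end{lemma}

\begin{proof}
\emph{Mass and excess.} Let each leaf put unit mass on every point that meets its interval, and the rest of its order on the leftmost such point. The \emph{hull} of a node is the interval of points on which its leaves put mass. The \emph{excess} at a point in the hull of the root is the total mass there minus one. By \eqref{straight}, the total excess is at most $\eta N$.

We will use the following fact:
\begin{equation}\label{mass}
\text{a node of order $\ge\ell$ puts mass $\ge\ell$ within distance $\ell$ of any point of its hull.}
\end{equation}
Indeed, the ball in question contains either the whole hull or at least $\ell$ of its points.

Call a division node $v$ \emph{clean} if the excess within distance $2L_v$ of its hull is less than $L_v/100$. This neighborhood has at most $9L_v$ points. Among the neighborhoods of the unclean nodes, choose a subfamily with the same union that covers no point more than twice. This shows that the hulls of the unclean nodes cover at most $1800\eta N$ points.

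Let $v$ be heavy and clean. By \eqref{mass}, its host puts mass at least $L_v$ within distance $L_v+1$ of the hull of $v$. Whatever it puts on that hull is excess. So the host covers at least $0.99L_v$ points outside the hull of $v$. It cannot cover that whole hull, since all the mass of $v$ would then be excess. Hence it protrudes on exactly one side, by at least $0.99L_v$ points. Call $v$ \emph{right-facing} or \emph{left-facing} accordingly.

\smallskip
\emph{Packing.} Fix a point $x$ and a number $j\ge1$. We claim that at most four right-facing nodes have $L_v\ge100j$ and rightmost flip within distance $j$ of $x$. It suffices to exclude three such nodes with disjoint sets of leaves, and three such nodes that are nested.

Suppose that three have disjoint sets of leaves, and let $L$ be the least of their scales $L_v$. By \eqref{mass}, they put mass at least $3L$ on the at most $2L+2j+1$ points within distance $L+j$ of $x$. This contradicts the cleanness of the node of scale $L$.

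Suppose that $v_1$ lies below $v_2$, which lies below $v_3$. Write $L'=L_{v_1}$ and $L''=L_{v_2}$. The hull of $v_2$ contains that of the host of $v_1$, so it contains $[x+j,x+0.9L']$. Let $z$ be the host of $v_2$. If the hull of $z$ had a point at or to the left of $x+j+1$, then $[x+j+1,x+0.9L']$ would be covered twice. This is impossible, because $v_1$ is clean. Hence the support of $z$ contains no flip of $v_2$.

Since $z$ and $v_2$ are linked, $z$ must flip a site $y$ in the support of $v_2$. This site lies to the right of $x+j+1$, so the parent of $z$ and $v_2$ also flips it. Since $v_2$ is clean, its hull has at least $0.99L''$ points, and $y$ is within distance $L''/100+1$ of the right end of that hull. The parent therefore covers every point within distance $L''/2$ of $y$.

Now follow the path from this parent towards the root. At each product node, the other child has order at least $L''$. If it flipped $y$, then by \eqref{mass} it would create excess $L''/2$ near $y$, contradicting the cleanness of $v_2$. So the flip at $y$ survives each product node. At a division node the path arrives through the main child, since its entry is off-diagonal, and again the flip survives. Thus $v_3$ flips $y$, which is a contradiction. The claim follows.

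\smallskip
\emph{Selection.} Go through the right-facing nodes in order of decreasing $u_v$. Select a node if its right window is disjoint from those already selected. Do the same with the left-facing nodes and their left windows. Suppose that both selected families have $\sum u_v\le b_1\lambda N$. We show that $u(g)\le b\lambda N$.

Every right-facing node $v'$ can be assigned to a selected node $v$ with $u_{v'}\le u_v$ whose rightmost flip is within distance $2j_v$ of its own. By the packing claim, at most four of the nodes assigned to $v$ have $L_{v'}\ge200j_v$. The others have their hulls within distance $1002j_v$ of the rightmost flip of $v$. The same holds on the left.

Let $\Omega$ be the union of these last hulls and the hulls of the unclean nodes. Its number of points satisfies
\[
|\Omega|_k+\eta N\le1801\eta N+2005\cdot2b_1N/\Theta\le0.06N .
\]
The maximal division nodes with hull in $\Omega$ have disjoint sets of leaves. Their total order is thus at most $|\Omega|_k+\eta N$. By (H4), all the division nodes with hull in $\Omega$ contribute at most $0.06(b+2)\lambda N$ to the cost.

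The nodes that are not heavy contribute at most $3\Theta^2\lambda N$. The remaining nodes contribute at most $8b_1\lambda N$. The sum of these three bounds is less than $4\Theta^2\lambda N=b\lambda N$.
\end{proof}

\subsection{Level Statistics}

Apart from the choice of centers, every operation in step $i$ looks only a distance $KL_i$ away. So the cells, terms and lists within distance $KL_k$ of a site, through step $k$, are determined by the couplings and the part of the record within distance $K_0L_k$ of it. Here $K_0$ is numerical, and large enough for all the uses below. Call this part the \emph{local record}. Counting tiles, we see that it has at most
\[
\prod_{i\le k}4^{KL_k/L_i}\le e^{KL_k}
\]
possible values.

\begin{lemma}\label{wegner}
Fix a local record, a graph in a list of step $k$, a division node $v$ of this graph, and an integer $u$ with $\Theta^2\lambda\le u\le2\lambda L_v$. Let $W$ be the right window of $v$ with radius $j=u/(\Theta\lambda)$, viewed as a set of sites. There is an event $\mathcal E$ with the following properties.
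\begin{enumerate}
\item It occurs whenever the local record is the given one and $u_v=u$.
\item It depends only on the couplings located in $W$ or to the left of $W$.
\item Conditionally on the couplings to the left of $W$, it has probability at most $e^{-u+2\lambda|W|}$.
\end{enumerate}
The mirror statement holds for the left window.
\end{lemma}

\begin{proof}
Let $s$ be the step of $v$, and write $\Delta_v=D_s(\tau)-D_s(\tau')$. In the first three parts of the proof we assume that the local record is the given one and that $u_v=u$. All the sets and steps chosen there depend only on the fixed data.

\smallskip
\emph{Choice of an observable.} For a flip $z$ of $v$, let $t(z)$ be the least $t\in[0,s]$ such that
\[
d_i(z,\cS_i')>\tfrac32R_1L_i\qquad\text{for all }t\le i<s .
\]
Since $z$ is regular in step $s$, it is regular in all the steps from $t(z)$ to $s$. Among the flips in the central cell of $W$, choose $y$ with $t=t(y)$ minimal.

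If $t=0$, put $X=Y=\{y\}$ and $G=\tilde G=\Sz_y$. Then $|\tilde G(\tau)-\tilde G(\tau')|=2$.

If $t\ge1$, some site of $\cS'_{t-1}$ lies within $d_{t-1}$-distance $\frac32R_1L_{t-1}=R_1L_t$ of $y$. Since $y$ is regular in step $t$, this site was deleted in step $t-1$. So $y$ lies in a cell $Y$ created in that step. All sites of $Y$ have the same distances $d_i$ to $\cS_i'$ for $i\ge t$. By minimality, every flip $z\in Y$ has $t(z)=t$. It therefore lies in the set $Z$ of sites within $d_{t-1}$-distance $2R_1L_t$ of the center of $Y$.

Let $G$ be the sum of the terms of $H$ whose support meets $\cN_t(Z)$. Put $X=\cN_t(Z)^+$ and $\tilde G=U_t^*GU_t$. Then $\tilde G$ is supported in $\cN_t(X)$, and $\cN_t^4(X)^+\subset Y$. By (H2), the operator $H_t-\tilde G=U_t^*(H-G)U_t$ acts trivially on $Z$.

Let $\hat\tau$ agree with $\tau$ on $Y$ and with $\tau'$ elsewhere. Then
\[
\tilde G(\tau)-\tilde G(\tau')=\tilde G(\hat\tau)-\tilde G(\tau')=H_t(\hat\tau)-H_t(\tau').
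\]
The operator $F_t$ does not reach $Y$, and the $V_I$ that do are small by \eqref{norm}. Applying \eqref{gap} in step $t$, we obtain
\begin{equation}\label{Gdiff}
|\tilde G(\tau)-\tilde G(\tau')|\ge\tfrac13e^{-\lambda L_t}.
\end{equation}
This holds for $t=0$ as well.

\smallskip
\emph{Choice of a box.} Let $i_0$ be the largest step with $10RL_{i_0}\le j$. It exists because $j\ge\Theta$, and $i_0\le s$ because $j\le2L_s/\Theta$. Since $L_{i_0}\ge j/(15R)$, we have $\gamma^{L_{i_0}/2}\le e^{-u}$.

Put $i=\max(i_0,t)$. Let $\tau''$ agree with $\tau$ on $\cN_i(X)$ and with $\tau'$ elsewhere. Apply Lemma \ref{ladder} in step $i$ to the interval $\cN_i(X)$ and the pair $\tau'',\tau'$. Its box is $Q=\cN_i^4(X)\cap\Lambda$, and $Q^+\subset W$. Indeed, $Q^+$ lies within $d_i$-distance $j$ of $y$ if $i=i_0$, and it lies in $Y$ if $i=t\ge1$. We obtain eigenvalues of $H_Q$ with
\begin{equation}\label{boxdiff}
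|E_\alpha-E_\beta-D_i(\tau'')+D_i(\tau')|\le e^{-u}.
\end{equation}

By the definition of $t$, the blocks of steps $t,\dots,i-1$ do not meet $Y$. In each of these steps, at most four gates meet $Y$. Hence \eqref{gate} gives $\|U_i^*GU_i-\tilde G\|\le\gamma^{L_t/2}\|G\|$. Also $\|G\|\le KL_t$ and $\tilde G(\tau'')=\tilde G(\tau)$. From \eqref{expect} and \eqref{Gdiff},
\[
|\langle G\rangle_\alpha-\langle G\rangle_\beta|\ge\tfrac14e^{-\lambda L_t}.
\]

Now $G$ is either $\partial H_Q/\partial h_y$, or a sum of terms $p\,\partial_pH_Q$ over at most $3|W|$ couplings $p$ located in $X$. We have $|p|\le1$ and $L_t\le|W|$. By first-order perturbation theory, some coupling $p$ located in $X$ satisfies
\begin{equation}\label{speed}
|\partial_p(E_\alpha-E_\beta)|\ge\theta:=\frac{e^{-\lambda|W|}}{12|W|}.
\end{equation}

\smallskip
\emph{The rest of the denominator.} Summing over diagonal terms $d$, we have
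\[
\Delta_v-\big[D_i(\tau'')-D_i(\tau')\big]=\sum_{d\text{ in }D_i}\big[d(\tau)-d(\tau'')\big]+\sum_{d\text{ in }D_s-D_i}\big[d(\tau)-d(\tau')\big].
\]
Only terms whose support contains a flip of $v$ contribute. Let $\omega$ be the right side with two classes of terms omitted: those whose range extends to the right of $W$, and those whose range meets $X$.

A contributing term of the first class has a range of $d_k$-diameter greater than $j$. It is therefore a perturbative term of a step later than $i_0$.

A term of the second class contributes nothing to the first sum, because its support lies in $\cN_i(X)$. In the second sum it cannot be a block term, by the definition of $t$. So it is a perturbative term of a step at least $i$.

In each step $i'\ge i_0$, at most $KL_{i'}^2$ contributing terms are thus omitted. By \eqref{norm}, their total is at most $\gamma^{L_{i_0}/2}\le e^{-u}$. Since $|\Delta_v|\le e^{1-u}$, \eqref{boxdiff} gives
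\begin{equation}\label{hit}
|E_\alpha-E_\beta+\omega|\le5e^{-u}.
\end{equation}

\smallskip
\emph{The event.} With the local record fixed, $\omega$ is defined for all values of the couplings. It depends on no coupling located in $X$ or to the right of $W$. Let $\mathcal E$ be the event that $H_Q$ has simple spectrum and that \eqref{speed} and \eqref{hit} hold for some $\alpha,\beta$ and some $p$ located in $X$. We have proved properties 1 and 2.

For property 3, fix $p$ and condition on all the other couplings, so that $\omega$ is constant. Put $n=2^{|Q|}$. Label the eigenvalues analytically in $p$, and let $f=E_\alpha-E_\beta$ be one of their at most $n^2$ differences. A solution of $f(p)=e$ is a root of the polynomial
\[
\det(H_Q\otimes1-1\otimes H_Q-e),
\]
which has degree at most $n^2$ in $p$. For all but finitely many $e$, this polynomial does not vanish identically. By the change of variables formula, the set where $|f+\omega|\le5e^{-u}$ and $|f'|\ge\theta$ has Lebesgue measure at most $10e^{-u}n^2/\theta$.

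Summing over $f$ and $p$, we bound the conditional probability of $\mathcal E$ by
\[
3|W|\,\rho_0\cdot10e^{-u}\,16^{|W|}/\theta\le e^{-u+2\lambda|W|}.\qedhere
\]
\end{proof}

\subsection{Block Probabilities}

\begin{proposition}\label{marked}
Let $c=\frac12\min(\nu,1)$. The probability $q_k$ that a given site is marked in step $k$ is at most $e^{-c\lambda L_k}$.
\end{proposition}

\begin{proof}
At most $KL_k^2$ intervals can cause the site to be marked. By LLA, each is resonant in the sense of case I with probability at most $e^{-\nu\lambda L_k}\max(C,1)^{30R_2L_k}$.

In case II, there is a graph of order $N\in[L_k,RL_k]$ with a family $\cV$ as in Lemma \ref{cover}. Fix the local record, the graph, the side of the windows, the family, and the integers $u_v$ for $v\in\cV$. There are $e^{KL_k}$ choices for the local record, the graph and the side. Since $u_v\le2\lambda L_v$, the number of choices for the family and the integers is at most
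\[
\exp\Big(N\sum_iL_i^{-1}\log(3\lambda L_i)\Big)\le e^{\lambda N}.
\]

The windows $W_v$ are disjoint. They lie within $d_k$-distance $N$ of the hull of the graph, so $\sum_v|W_v|\le21R_2N$ by (H1). Reveal the couplings from left to right in the case of right windows, and from right to left otherwise. By Lemma \ref{wegner}, the probability of the fixed data is at most
\[
\prod_{v\in\cV}e^{-u_v+2\lambda|W_v|}\le e^{-(b_1-42R_2)\lambda N}.
\]
Since $b_1=100R_2$, this outweighs all the counting factors.
\end{proof}

\begin{proposition}\label{sparse}
There is $c_1>0$, depending only on $\nu$, such that
\[
p_k:=\sup_xP(x\in\cS_k')\le e^{-c_1\lambda(1+k^2)}\qquad\text{for all }k\ge0 .
\]
\end{proposition}

\begin{proof}
Suppose that $x\in\cS_k'$ is not deleted in step $k$. Then $\cS_k'$ contains two sites within distance $2\ell_k$ of $x$ that are more than $L_k$ apart. Otherwise, the tile containing the leftmost site of $\cS_k'$ in this neighborhood would be a center, and $x$ would be deleted.

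Put $k'=\lceil4k/5\rceil$. Each of the two sites either lies in $\cS'_{k'}$ or was marked in a later step. The event $z\in\cS_{k'}'$ depends only on the couplings within distance $K\ell_{k'}$ of $z$. Choose a numerical $k_0$ so that, for $k\ge k_0$, we have $2K\ell_{k'}<L_k$ and $2k'^2\ge(k+1)^2+k$. By independence,
\[
p_{k+1}\le(5\ell_k)^2p_{k'}^2+5\ell_k\sum_{i>k'}q_i\qquad(k\ge k_0).
\]

For $k\le k_0$, we have $p_k\le\sum_iq_i\le2e^{-c\lambda}$. Choose $c_1$ small enough that this gives the assertion for $k\le k_0$, and that $cL_i\ge2c_1(1+i^2)$ for all $i$. By induction,
\[
p_{k+1}\le K\ell_k^2\,e^{-2c_1\lambda(1+k'^2)}\le K\ell_k^2\,e^{-c_1\lambda(1+k)}\,e^{-c_1\lambda(1+(k+1)^2)} .
\]
For $\lambda$ large, $K\ell_k^2e^{-c_1\lambda(1+k)}\le1$ for all $k$.
\end{proof}

\section{Diagonalization and Conclusion of Proof}

The set $\cS_k'$ lies within distance $KL_k$ of $\Lambda$. By Proposition \ref{sparse} and the Borel--Cantelli lemma, it is almost surely empty for all large $k$. Then $F_k=0$, and the off-diagonal part of $H_k$ tends to zero by \eqref{norm}. By \eqref{gate}, $U_k$ converges to a unitary $U$. Hence $U^*HU$ is diagonal, and the eigenstates of $H$ are the vectors $U|\sigma\rangle$.

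\paragraph{Proof of \eqref{T1}.}
Outside an event of probability $\sum_kKL_kp_k\le e^{-c_1\lambda/2}$, we have $d_k(x,\cS_k')>2R_1L_k$ for every $k$. Then $x$ lies in no block, and \eqref{gate} gives
\[
\|U^*\Sz_xU-\Sz_x\|\le K\sum_k\gamma^{0.8L_k}\le\gamma^{1/2}.
\]
Since $e^{-\lambda}=\gamma^{1/M}$, this proves \eqref{T1}.

\paragraph{Proof of \eqref{T2} and \eqref{T3}.}
Say that an operator \emph{ends at $z$} if it has interval $(-\infty,z]$. We claim that, for every $k$,
\begin{equation}\label{tail}
U_k^*\cO U_k=\sum_{z\ge x}\cO_z,\qquad\sum_z\gamma^{-0.8\,d_k(x,z)}\|\cO_z\|\le2,
\end{equation}
where $\cO_z$ ends at $z$.

To see this, conjugate an operator ending at $z$ by one layer of step $i$. The gates of the layer commute. Those that lie to one side of $\{z,z+1\}$ change neither the norm nor the end, and at most one other gate remains. Expand that gate in nested commutators. A commutator with a piece $A_{I,I'}$ either vanishes or moves the end by $d_i$-distance at most $|I'|_i$. By \eqref{gate}, the layer multiplies the weighted sum in \eqref{tail} by at most $\exp(2\gamma^{L_i/20})$. A block unitary preserves the norm and moves the end only within a new cell. The product of all these factors is at most $2$, which proves \eqref{tail}.

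The mirror argument gives $U_k^*\cO'U_k=\sum_{z'\le y}\cO'_{z'}$, where $\cO'_{z'}$ has interval $[z',\infty)$, with the corresponding bound. If $z<z'$, then $\cO_z$ and $\cO'_{z'}$ flip disjoint sets of spins. Their connected correlation then vanishes in every basis state $|\sigma\rangle$. If $z\ge z'$, then $d_k(x,z)+d_k(z',y)\ge d_k(x,y)$. Letting $k\to\infty$, we obtain
\begin{equation}\label{corr}
\max_\alpha|\langle\cO;\cO'\rangle_\alpha|\le8\,\gamma^{0.8\inf_kd_k(x,y)} .
\end{equation}

Let $k_1$ be the largest step with $90R_2L_{k_1}\le r$, or $0$ if there is none. Then $r\le KL_{k_1}$. The probability that a cell created in some step $k\ge k_1$ meets $[x,y]$ is at most
\[
\sum_{k\ge k_1}KL_kp_k\le e^{-c_1\lambda(1+k_1^2)/2}\le\gamma^{\kappa(1+\log^2r)}
\]
for a suitable $\kappa>0$. Outside this event, $\inf_kd_k(x,y)=d_{k_1}(x,y)$. This equals $r$ if $k_1=0$. Otherwise, by (H1), it is at least
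\[
r-\frac r5-\frac{r+1}{100}\ge\frac34r .
\]
The right side of \eqref{corr} is then at most $8\gamma^{0.6r}\le\gamma^{r/2}$, which proves \eqref{T2}.

The connected correlation never exceeds $2$ in modulus. So the left side of \eqref{T3} is at most $\gamma^{r/2}+2\gamma^{\kappa(1+\log^2r)}$. Decreasing $\kappa$ gives \eqref{T3} and completes the proof of Theorem \ref{main}. \qed

\appendix
\section{Index of Notation}

\begin{tabular}{ll}
$L_k$, $\ell_k$, $R$, $R_1$, $R_2$, $\eta$, $b$, $b_1$, $\Theta$, $\lambda$ & Section 3.1\\
Interval, entry, flip, tile, record, range & Section 3.1\\
Cell, $|X|_k$, $d_k$, $n_k$, $\cN_k$ & Section 3.1\\
Graph, host, linked, order, $\Delta_v$, $u_v$, cost, weight & Section 3.2\\
$H_k$, $D_k$, $V_I$, $F_k$, $\cS_k$, lists & Section 3.3\\
Resonant interval, $\cS_k'$, regular site & Section 3.4\\
Short term, piece, gate & Section 3.5\\
Center, block, $O_B$ & Section 3.6\\
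Heavy node, window, hull, excess, clean node & Section 4.1\\
Local record & Section 4.2
\end{tabular}

\end{document}
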